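\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\def\CC{{\mathbb C}} \def\DD{{\mathbb D}} \def\PP{{\mathbb P}}
\def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}}
\def\cF{{\cal F}} \def\cG{{\cal G}} \def\cH{{\cal H}} \def\cL{{\cal L}}
\def\cU{{\cal U}} \def\cW{{\cal W}}
\def\ve{\varepsilon}
\def\Ga{\Gamma}
\def\La{\Lambda}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\supp{\operatorname{supp}}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{ques}{Question}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{theor}[lemm]{Theorem}
\newtheorem{defi}[lemm]{Definition}
\newtheorem{rema}[lemm]{Remark}
\newenvironment{demo}[1][Proof]{\medskip\noindent{\bf #1: }}{\hfill$\Box$\medskip}

\title{Cantor sets with hyperbolic complement\\ and a three-hyperplane Picard theorem}
\author{Claude}
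\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A closed subset of an $n$-dimensional complex manifold does not affect the Kobayashi distance if its $(2n-2)$-dimensional Hausdorff measure vanishes. We show that being totally disconnected gives no such conclusion. Every compact complex manifold of dimension $n\ge2$ contains a Cantor set of finite $(2n-2)$-dimensional measure whose complement is hyperbolically embedded, and this property survives $C^1$-small deformations of the set.

In $\PP^n$ we determine how much has to be removed. In every dimension the infimum of the measure is three times the volume of a hyperplane, and it is approached by Cantor sets. We also construct compact Cantor sets in $\CC^n$, of the least possible Hausdorff dimension, whose complement has a non-degenerate Kobayashi metric on a ball. These complements are not Oka manifolds.

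\medskip
\noindent{\bf keywords:} blender, Brody curve, Cantor set, Hausdorff measure, Kobayashi hyperbolicity, Oka manifold, Picard theorem.
\end{abstract}

\section{Introduction}

\subsection{Background and setting}

The theorems of Picard and Montel say that removing three points from the Riemann sphere makes it hyperbolic. In higher dimension the role of the points is traditionally played by hypersurfaces, and the required degree grows with the dimension. The complement of $2n+1$ hyperplanes in general position in $\PP^n$ is hyperbolically embedded \cite{Gr77}. The complement of $2n$ hyperplanes is never hyperbolic \cite{Sn}, and neither is the complement of a generic hypersurface of degree $2n$ \cite{Za}.

Let us fix the terminology (see Section~\ref{s.def} for the remaining definitions).

\begin{defi}[Hyperbolic embedding]
An open subset $\Omega$ of a compact Hermitian manifold $M$ is \emph{hyperbolically embedded} if there is $C$ such that $|f'(0)|\le C$ for every holomorphic map $f\colon\DD\to\Omega$.
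\end{defi}

Such a set $\Omega$ is Kobayashi hyperbolic and contains no entire curve.

Sets that are much smaller than a hypersurface are known to be invisible. Removing an analytic set of codimension two does not change the Kobayashi distance \cite{CO,CHO}. By Poletskii and Shabat \cite{PS}, the same holds for every closed set of zero Hausdorff measure $\cH^{2n-2}$; see also \cite[Section 3.2]{Ko}. Recent results of Oka theory point in the same direction. The Oka-1 property survives the removal of such sets \cite{AF}. For $n\ge2$, the complement in $\CC^n$ of a polynomially convex compact set, for instance of a countable one, is an Oka manifold \cite{Ku1,Ku2}.

These results leave the following questions undecided. The formulation is ours, and we know of no earlier answer.

\begin{ques}\label{q.main}
Let $n\ge 2$.
\begin{itemize}
\item Can the removal of a totally disconnected compact set make a compact complex $n$-manifold hyperbolic? Can this happen at the critical size $\cH^{2n-2}<\infty$?
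\item How much $\cH^{2n-2}$-measure must be removed from $\PP^n$?
\item Is the complement of every Cantor set in $\CC^n$ an Oka manifold?
\end{itemize}
\end{ques}

In this paper we answer the three of them.

\subsection{Cantor sets in compact manifolds}

\begin{theo}\label{t.robust}
Let $M$ be a compact complex manifold of dimension $n\ge2$. There are a Cantor set $K\subset M$ with $\cH^{2n-2}(K)<\infty$ and a $C^1$-neighborhood $\cU$ of the identity in ${\rm Diff}^1(M)$ such that $M\setminus\varphi(K)$ is hyperbolically embedded in $M$ for every $\varphi\in\cU$.
\end{theo}

By \cite{PS}, the measure of $K$ cannot vanish unless $M$ is already hyperbolic. The proof uses little of the complex structure. It applies equally to pseudo-holomorphic curves and to minimal surfaces, see Theorem~\ref{t.curves}.

\begin{coro}[Picard and Montel]
For $K$ as in Theorem~\ref{t.robust}, every entire curve of $M$ meets $K$. For every complex manifold $X$, the holomorphic maps $X\to M\setminus K$ form a normal family of maps into $M$.
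\end{coro}

Indeed, the bound on the derivatives of discs gives equicontinuity, and it forces maps from $\CC$ to be constant.

In projective space we find the exact threshold. Endow $\PP^n$ with the Fubini--Study metric and denote by ${\sf v}_n$ the measure $\cH^{2n-2}$ of a hyperplane. A reduced hypersurface of degree $d$ has measure $d\,{\sf v}_n$. So the classical examples above have measure $(2n+1)\,{\sf v}_n$.

\begin{theo}\label{t.three}
Let $n\ge2$.
\begin{itemize}
\item {\bf (upper bound)} For every $\delta>0$ there is a Cantor set $K\subset\PP^n$, contained in the $\delta$-neighborhood of $\{z_0z_1z_2=0\}$, such that
$$\cH^{2n-2}(K)<3\,{\sf v}_n+\delta$$
and $\PP^n\setminus K$ is hyperbolically embedded in $\PP^n$.
\item {\bf (lower bound)} Every closed set $K\subset\PP^n$ whose complement contains no entire curve satisfies $\cH^{2n-2}(K)\ge 3\,{\sf v}_n$.
\end{itemize}
\end{theo}

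Thus, when the exceptional set is counted by its measure, Picard's constant is three in every dimension. We do not know whether the infimum is attained.

\subsection{Cantor sets in affine space}

A compact subset of $\CC^n$, $n\geq 2$, misses many lines, so its complement is never hyperbolic. Holomorphic functions also extend across it when its complement is connected. Nevertheless, a Cantor set can confine holomorphic discs almost as a sphere does. The critical size is now given by the gauge
$$h_0(r)=\frac{r^{2n-2}}{\log(1/r)}.$$

\begin{theo}\label{t.affine}
Let $n\ge2$.
\begin{itemize}
\item {\bf (existence)} Let $0<\delta<1/2$ and let $h$ be a gauge with $\liminf_{r\to0}h(r)/h_0(r)=0$. There are a Cantor set $K\subset\{1<|z|<1+\delta\}$ with $\cH^h(K)=0$ and a smooth plurisubharmonic function $u\colon\CC^n\setminus K\to[0,1]$ such that
$$u(z)=1-\delta+\tfrac\delta8|z|^2\quad\mbox{for }|z|\le1,\qquad u(z)=0\quad\mbox{for }|z|\ge1+\delta .$$
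\item {\bf (sharpness)} If $K\subset\CC^n$ is compact and $\cH^{h_0}(K)<\infty$, then every bounded plurisubharmonic function on $\CC^n\setminus K$ is constant.
\end{itemize}
\end{theo}

\begin{coro}\label{c.oka}
For every $n\ge2$ there is a Cantor set $K\subset\CC^n$ of Hausdorff dimension $2n-2$ such that the Kobayashi--Royden pseudometric of $\CC^n\setminus K$ is non-degenerate at every point of the open unit ball. In particular, $\CC^n\setminus K$ is not an Oka manifold.
\end{coro}

By \cite{PS}, the dimension in this corollary cannot be lowered. By \cite{Ku2}, the set $K$ is not polynomially convex. Cantor sets with large polynomial hulls were constructed by Vitushkin \cite{Vi} and J\"oricke \cite{Jo}. Those results concern analytic objects attached to the set, whereas here all discs avoiding it have to be controlled.

\subsection{The mechanism and related constructions}

Theorems~\ref{t.robust} and \ref{t.three} rest on a Cantor set that meets transverse discs as if it were a submanifold. This is the superposition property of the blenders of Bonatti and D\'\i az \cite{BD96,BD12}. We prove it by their argument: a disc that crosses one piece of the set crosses one of its overlapping sub-pieces. Blenders meeting holomorphic discs appear in \cite{Du}. Our sets differ from these in that the overlaps shrink from one generation to the next, which keeps the measure almost unchanged. The pieces are also displaced so little that tangencies of any finite order are detected.

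Cantor sets of finite codimension-one measure that obstruct paths were built by Hakobyan and Herron \cite{HH}. Discrete sets unavoidable by non-degenerate maps $\CC^n\to\CC^n$ are due to Rosay and Rudin \cite{RR}. The combination of Brody's lemma with Hurwitz's theorem is Green's \cite{Gr77}. The reduction of Brody curves to exponentials is as in \cite{BeDu}. In Theorem~\ref{t.affine}, the logarithmic size of the holes is the one known for perforated domains \cite{RT}, and the passage to the Kobayashi metric is Sibony's \cite{Si}.

\medskip

Section~\ref{s.def} collects the definitions and the results that we quote. Section~\ref{s.blender} introduces flat blenders and proves their superposition property. Theorem~\ref{t.robust} is deduced in Section~\ref{s.robust}. In Section~\ref{s.three} we replace pieces of hypersurfaces by flat blenders and prove Theorem~\ref{t.three}. Section~\ref{s.affine}, which is independent of the three preceding ones, contains the proofs of Theorem~\ref{t.affine} and Corollary~\ref{c.oka}.

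\section{Definitions and notations}\label{s.def}

The \emph{Kobayashi--Royden pseudometric} of a complex manifold $\Omega$ is
$$\kappa_\Omega(x;v)=\inf\{1/R:\ R>0,\ f\colon\DD\to\Omega\mbox{ holomorphic},\ f(0)=x,\ f'(0)=Rv\}.$$
It is \emph{non-degenerate} at $x$ if $\kappa_\Omega(x;v)\ge c|v|$ for some $c>0$. About Oka manifolds we only use that every tangent vector is the derivative of a holomorphic map from $\CC$, so that $\kappa$ vanishes identically, see \cite{Fo}.

An \emph{entire curve} is a non-constant holomorphic map defined on $\CC$. In a compact Hermitian manifold, a \emph{Brody curve} is an entire curve with bounded derivative.

\begin{theor}[Brody, \cite{Br}]\label{t.brody}
Let $M$ be compact and let $f_j\colon\DD\to M$ be holomorphic with $|f_j'(0)|\to\infty$. Along a subsequence there are affine maps $A_j$ of $\CC$ such that $f_j\circ A_j$ converges locally uniformly on $\CC$ to a Brody curve.
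\end{theor}

\begin{theor}[Fujimoto, Green, \cite{Fu,Gr72}]\label{t.green}
No entire curve of $\PP^n$ omits $2n+1$ hyperplanes in general position.
\end{theor}

\begin{rema}\label{r.green}
Every entire curve meets one of these hyperplanes without being contained in it. Otherwise it lies in $s\le n-1$ of them and omits the others. It then omits $2n+1-s\ge2(n-s)+1$ hyperplanes in general position in a $\PP^{n-s}$, which is impossible.
\end{rema}

A \emph{Cantor set} is a non-empty, compact, totally disconnected metric space without isolated points. A compact metric space that is a countable union of totally disconnected compact sets is totally disconnected. In particular, a finite union of Cantor sets in a manifold is a Cantor set, whether or not they are disjoint.

\medskip
\noindent{\bf Standing notation:}
\begin{itemize}
\item $\DD$ is the open unit disc and $\overline D(\zeta,t)$ is the closed disc of center $\zeta$ and radius $t$.
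\item $\cH^k$ is the Hausdorff measure, normalized to agree with the volume on $k$-dimensional submanifolds.
\item A \emph{gauge} is a continuous non-decreasing function $h$ with $h(0)=0$. The measure $\cH^h$ is defined by the sums $\sum h({\rm diam}\,U_i)$.
\item $\cL u(\xi)=\sum u_{z_i\bar z_j}\xi_i\bar\xi_j$ is the Levi form of $u$.
\end{itemize}

\section{Flat blenders}\label{s.blender}

In this section we replace the cube $[-1,1]^k\times\{0\}\subset\RR^k\times\CC$ by a Cantor set of almost the same measure, which is met by the discs that cross the cube.

\subsection{Construction}

Fix $k\ge1$ and $0<\ve\le1/(4k)$. For $j\ge0$ let
$$\ve_j=4^{-j}\ve,\qquad \theta_j=e^{-1/\ve_j},\qquad s_0=1,\qquad s_{j+1}=\tfrac12s_j+\ve_j .$$
Then $1\le2^js_j\le1+4\ve$. Since $\theta_{j+1}=\theta_j^4$ and $\theta_0\le e^{-4k}$, we also have
\begin{equation}\label{e.theta}
\sum_{i>j}\theta_i\le2\theta_j^4<2^{-k}\theta_j .
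\end{equation}
Choose a bijection $\nu\colon\{-1,1\}^k\to\{0,2^{-k},\dots,1-2^{-k}\}$. To a finite or infinite word $w=\omega_0\omega_1\cdots$ with letters in $\{-1,1\}^k$ associate
$$x_w=\tfrac12\sum_i s_i\,\omega_i\in\RR^k,\qquad y_w=\sum_i\theta_i\,\nu(\omega_i)\in\RR\subset\CC .$$

\begin{defi}[Flat blender]
The \emph{flat blender} $\Ga_\ve\subset\RR^k\times\CC$ is the set of points $(x_w,y_w)$, where $w$ is an infinite word.
\end{defi}

Note that $\Ga_\ve\subset[-1-4\ve,1+4\ve]^k\times[0,2\theta_0]$.

\begin{lemm}\label{l.measure}
The set $\Ga_\ve$ is a Cantor set and $\cH^k(\Ga_\ve)\le(2+8\ve)^k$.
\end{lemm}

\begin{demo}
The map $w\mapsto(x_w,y_w)$ is continuous on the space of infinite words. By \eqref{e.theta}, its second coordinate is injective. So $\Ga_\ve$ is a Cantor set.

Let $Q=[-1-4\ve,1+4\ve]^k$. Given $\eta>0$, cover $Q\times\{0\}$ by finitely many open subsets of $\RR^k\times\CC$ whose Hausdorff sum is less than $(2+8\ve)^k+\eta$. The points of $\Ga_\ve$ whose code begins with a word $w$ of length $j$ lie in
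$$(x_w,y_w)+2^{-j}\big(Q\times[0,2^{j+1}\theta_j]\big).$$
As $2^j\theta_j\to0$, for large $j$ this set is covered by a copy of our covering scaled by $2^{-j}$. There are $2^{kj}$ words of length $j$, and each contributes at most $2^{-kj}((2+8\ve)^k+\eta)$.
\end{demo}

\subsection{The superposition property}

\begin{defi}[Crossing discs]
Let $L\ge2$ and let $q\ge1$ be an integer. A continuous map $F=(X,Y)\colon\overline\DD\to\RR^k\times\CC$ is an \emph{$(L,q)$-disc} if:
\begin{description}
\item[D1)] $X$ is $L$-Lipschitz;
\item[D2)] there is $\zeta_0$ with $|\zeta_0|\le1/4$, $Y(\zeta_0)=0$ and $X(\zeta_0)\in[-1,1]^k$;
\item[D3)] if $|\zeta|\le1/2$ and $0<t\le1/L$, then $Y(\overline D(\zeta,t))\supset\overline D\big(Y(\zeta),(t/L)^q\big)$.
\end{description}
\end{defi}

\begin{prop}\label{p.super}
Given $k,L,q$, for all sufficiently small $\ve$ the image of every $(L,q)$-disc meets $\Ga_\ve$.
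\end{prop}

\begin{demo}
Take $\ve$ so small that $e^{-1/t}\le(t/L^2)^q$ for all $0<t\le\ve$. For a word $w$ of length $j$ let $Q_w=x_w+[-s_j,s_j]^k$. We construct words $w_j$ of length $j$, each extending the previous one, and points $\zeta_j$ such that
$$Y(\zeta_j)=y_{w_j},\qquad X(\zeta_j)\in Q_{w_j},\qquad|\zeta_{j+1}-\zeta_j|\le\ve_j/L .$$
The last inequality gives $|\zeta_j|\le\frac14+\frac{4\ve}{3L}\le\frac12$. The case $j=0$ is {\bf D2)}.

Suppose that $w=w_j$ and $\zeta_j$ are given. The cube $Q_w$ is the union of the $2^k$ cubes of half-side $s_j/2$ centered at the points $x_{w\omega}$. Choose $\omega$ so that $X(\zeta_j)$ lies in the corresponding one, and put $w_{j+1}=w\omega$. We have $|y_{w\omega}-y_w|\le\theta_j\le(\ve_j/L^2)^q$. So {\bf D3)}, with $t=\ve_j/L$, gives $\zeta_{j+1}\in\overline D(\zeta_j,\ve_j/L)$ with $Y(\zeta_{j+1})=y_{w\omega}$. By {\bf D1)}, $|X(\zeta_{j+1})-X(\zeta_j)|\le\ve_j$. As $s_{j+1}=s_j/2+\ve_j$, the point $X(\zeta_{j+1})$ belongs to $Q_{w\omega}$.

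The points $\zeta_j$ converge to some $\zeta$. Since $s_j\to0$, one has $F(\zeta)=(x_w,y_w)$, where $w$ is the limit word.
\end{demo}

\subsection{Two families of crossing discs}

Let $\iota(\zeta)=(0,\zeta)$ be the vertical disc.

\begin{lemm}[Transverse discs]\label{l.transverse}
Every $C^1$ map $F\colon\overline\DD\to\RR^k\times\CC$ with $\sup|F-\iota|<1/10$ and $\sup\|dF-d\iota\|<1/10$ is a $(2,1)$-disc.
\end{lemm}

\begin{demo}
Condition {\bf D1)} is clear. Let $|\zeta|\le1/2$, $t\le1/2$ and $|y-Y(\zeta)|\le t/2$. The map $\zeta'\mapsto\zeta'-Y(\zeta')+y$ is a contraction of $\overline D(\zeta,t)$ into itself, and its fixed point solves $Y(\zeta')=y$. This is {\bf D3)}. Taking $\zeta=0$, $t=1/4$ and $y=0$ gives {\bf D2)}.
\end{demo}

In the next lemma $k=2n-2$ and $\RR^k=\CC^{n-1}$.

\begin{lemm}[Holomorphic discs]\label{l.holomorphic}
Let $F_j=(X_j,Y_j)$ be holomorphic maps converging uniformly to $F=(X,Y)$ on a disc around $\zeta_*$. Assume that $Y(\zeta_*)=0$, $Y\not\equiv0$ and $X(\zeta_*)\in(-1,1)^k$. Then there are $r,L,q$ such that $\zeta\mapsto F_j(\zeta_*+r\zeta)$ is an $(L,q)$-disc for all large $j$.
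\end{lemm}

\begin{demo}
Let $q$ be the order of vanishing of $Y$ at $\zeta_*$. After the change of variable $\zeta_*+r\zeta$ with $r$ small, the convergence holds near $\overline\DD$, and on $\overline\DD$ we have $X\in(-1,1)^k$ and $Y^{(q)}\ne0$. For large $j$, condition {\bf D1)} with a fixed $L$ follows from Cauchy's estimates, and {\bf D2)} from Hurwitz's theorem. Moreover, there are $c,C>0$ such that, for large $j$ and $|\zeta|,|v|\le1/2$,
$$|Y_j(\zeta+v)-Y_j(\zeta)-P(v)|\le C|v|^{q+1}.$$
Here $P$ is a polynomial of degree $q$, depending on $j$ and $\zeta$, with $P(0)=0$ and leading coefficient of modulus at least $c$.

Let $0<t\le1/2$. The $q$ open intervals of length $t/q$ centered at the moduli of the roots of $P$ do not cover $[0,t]$, because one of them is centered at $0$. So there is a circle $|v|=t'\in(0,t]$ on which $|P|\ge c\,(t/2q)^q$. If $L$ is large enough and $t\le1/L$, on this circle
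$$|Y_j(\zeta+v)-Y_j(\zeta)|\ge c\,(t/2q)^q-Ct^{q+1}>(t/L)^q .$$
The function $Y_j(\zeta+v)-Y_j(\zeta)$ vanishes at $v=0$, so Rouch\'e's theorem gives {\bf D3)}.
\end{demo}

\section{Robust hyperbolicity}\label{s.robust}

In this section we prove Theorem~\ref{t.robust} for a wider class of maps.

\begin{defi}[$\La$-curves]
Let $M$ be a Riemannian manifold and $\La\ge1$. A $C^2$ map $f$ from a plane domain, with coordinate $x+iy$, to $M$ is a \emph{$\La$-curve} if
$$|\nabla_xf_x+\nabla_yf_y|\le\La\,\|df\|^2\qquad\mbox{and}\qquad\|df\|^2\le\La\,|f_x\wedge f_y| .$$
\end{defi}

This notion is invariant under complex affine changes of the variable.

\begin{rema}\label{r.curves}
Conformal harmonic maps are $1$-curves. If $M$ is compact and $J$ is an almost complex structure, the $J$-holomorphic maps are $\La$-curves for some $\La=\La(J)$. Indeed, differentiating $f_y=Jf_x$ gives
$$\nabla_xf_x+\nabla_yf_y=(\nabla_{f_y}J)f_x+J(\nabla_{f_x}J)f_x ,$$
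and $|v\wedge Jv|\ge c|v|^2$ by compactness. One value of $\La$ serves a $C^1$-neighborhood of $J$.
\end{rema}

By this remark, Theorem~\ref{t.robust} is a particular case of the following one.

\begin{theor}\label{t.curves}
Let $M$ be a closed Riemannian manifold of dimension $m\ge3$, and let $\La\ge1$ and $a>0$. There are a Cantor set $K$ with $\cH^{m-2}(K)<\infty$ and a $C^1$-neighborhood $\cU$ of the identity such that
$$\|df(0)\|\le2a$$
for every $\varphi\in\cU$ and every $\La$-curve $f\colon\DD\to M\setminus\varphi(K)$.
\end{theor}

\begin{demo}
Let $\cF$ be the set of $\La$-curves $g\colon\DD\to M$ with $\|dg(0)\|=a$ and $\|dg\|\le2a$. We first find $K$ meeting all of them, and then reduce the theorem to this case.

\medskip\noindent{\bf Step 1: compactness.}
Embed $M$ in a Euclidean space. The maps of $\cF$ are uniformly bounded and have uniformly bounded Laplacians. By the interior estimates for the Laplace operator, their restrictions to $\overline D(0,1/2)$ are bounded in $C^{1,1/2}$. So the $C^1$-closure $\cG$ of these restrictions is compact. Every $g\in\cG$ satisfies $|g_x\wedge g_y|(0)\ge a^2/\La$, hence it is an immersion at $0$.

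\medskip\noindent{\bf Step 2: the set $K$.}
Let $k=m-2$ and fix $\ve$ given by Proposition~\ref{p.super} for $(2,1)$-discs. For $g\in\cG$ choose a chart $\Phi$ with values in $\RR^k\times\CC$ such that $\Phi(g(0))=0$ and $d(\Phi\circ g)(0)=\iota$. For small $r$, the set $r\,\Ga_\ve$ lies in the range of $\Phi$, and
$$\zeta\mapsto r^{-1}\Phi(g(r\zeta))$$
satisfies the hypothesis of Lemma~\ref{l.transverse}. This remains true when $g$ is replaced by any map in a $C^1$-open neighborhood $\cW_g$ of $g$. Therefore every map of $\cW_g$ meets the Cantor set $K_g=\Phi^{-1}(r\,\Ga_\ve)$.

Cover $\cG$ by finitely many sets $\cW_g$ and let $K$ be the union of the corresponding sets $K_g$. It is a Cantor set, of finite measure by Lemma~\ref{l.measure}. As $\cG$ is compact, there is $\cU$ such that $\varphi^{-1}\circ g$ belongs to one of the chosen neighborhoods for all $\varphi\in\cU$ and $g\in\cG$. Hence every curve of $\cF$ meets $\varphi(K)$.

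\medskip\noindent{\bf Step 3: reparametrization.}
Let $f\colon\DD\to M$ be a $\La$-curve with $\|df(0)\|>2a$. Choose $R<1$ with $R\,\|df(0)\|>2a$, and let $\zeta_0$ maximize $(R-|\zeta|)\,\|df(\zeta)\|$ on $\overline D(0,R)$. Put $\rho=a/\|df(\zeta_0)\|$, so that $\rho<(R-|\zeta_0|)/2$. On $\overline D(\zeta_0,\rho)$ we have $R-|\zeta|\ge(R-|\zeta_0|)/2$, and thus $\|df\|\le2\|df(\zeta_0)\|$. Therefore $\zeta\mapsto f(\zeta_0+\rho\zeta)$ belongs to $\cF$, and $f$ meets $\varphi(K)$.
\end{demo}

\section{Three hyperplanes}\label{s.three}

The upper bound of Theorem~\ref{t.three} is proved in two steps. In Section~\ref{ss.shatter} we show that pieces of hypersurfaces crossed by all Brody curves can be replaced by a Cantor set of almost the same measure. In Section~\ref{ss.patches} we find such pieces in $\PP^n$. The lower bound is proved in Section~\ref{ss.lower}. Throughout this section $k=2n-2$.

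\subsection{From patches to Cantor sets}\label{ss.shatter}

\begin{defi}[Patches]
A \emph{patch} in a complex manifold $M$ is a pair $(A,D)$, where $D$ is a smooth complex hypersurface of an open subset of $M$ and $A\subset D$ is compact and non-empty. An entire curve $f$ \emph{crosses} the patch if there is $\zeta_*$ such that $f(\zeta_*)\in A$ and no neighborhood of $\zeta_*$ is mapped into $D$.
\end{defi}

\begin{prop}\label{p.shatter}
Let $M$ be a compact Hermitian manifold of dimension $n\ge2$. Let $(A_i,D_i)$, $1\le i\le N$, be patches such that every Brody curve crosses one of them. Then for every $\delta>0$ there is a Cantor set $K$ in the $\delta$-neighborhood of $\bigcup A_i$ such that $M\setminus K$ is hyperbolically embedded and
$$\cH^k(K)\le\sum_i\cH^k(A_i)+\delta .$$
\end{prop}

\begin{demo}
Fix a small $\eta>0$. Cover $A_i$ by finitely many holomorphic charts with values in $\CC^{n-1}\times\CC$ that have diameter less than $\delta$, send $D_i$ to $\CC^{n-1}\times\{0\}$, and are $(1+\eta)$-bi-Lipschitz. Split $A_i$ into finitely many Borel sets, each contained in one of these charts. In its chart, cover each of these sets by countably many small open cubes of $\CC^{n-1}\times\{0\}$ whose total volume is almost the Lebesgue measure of the set. Finally, extract a finite subcovering of $A_i$.

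Doing this for every $i$, we get finitely many charts $\Phi_\alpha$, which we center at the cubes, and numbers $\lambda_\alpha>0$ with the following properties:
\begin{itemize}
\item each $A_i$ is covered by the sets $\Phi_\alpha^{-1}\big(\lambda_\alpha(-1,1)^k\times\{0\}\big)$ coming from the charts of $D_i$;
\item the range of $\Phi_\alpha$ contains $\lambda_\alpha\big([-2,2]^k\times\overline\DD\big)$;
\item $\sum_\alpha(2\lambda_\alpha)^k\le(1+\eta)^k\sum_i\cH^k(A_i)+\eta$.
\end{itemize}
Define the Cantor set
$$K_\ve=\bigcup_\alpha\Phi_\alpha^{-1}(\lambda_\alpha\Ga_\ve).$$
By Lemma~\ref{l.measure}, $\cH^k(K_\ve)\le(1+\eta)^k(1+4\ve)^k\sum_\alpha(2\lambda_\alpha)^k$. So $K_\ve$ has the required measure and position if $\eta$ and $\ve$ are small.

We claim that $M\setminus K_\ve$ is hyperbolically embedded for all small $\ve$. Otherwise there are $\ve(j)\to0$ and holomorphic discs $f_j\colon\DD\to M\setminus K_{\ve(j)}$ with $|f_j'(0)|\ge j$. By Theorem~\ref{t.brody}, after reparametrization a subsequence converges to a Brody curve $f$. This curve crosses some $(A_i,D_i)$ at a point $\zeta_*$. Choose $\alpha$ whose open cube, contained in $D_i$, contains $f(\zeta_*)$. Near $\zeta_*$, the maps $F_j=\lambda_\alpha^{-1}\Phi_\alpha\circ f_j$ satisfy the hypotheses of Lemma~\ref{l.holomorphic}. Hence they contain $(L,q)$-discs, with $L$ and $q$ independent of $j$. By Proposition~\ref{p.super}, $F_j$ meets $\Ga_{\ve(j)}$ for large $j$. This contradicts the choice of $f_j$.
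\end{demo}

\subsection{Patches in projective space}\label{ss.patches}

Let $H_i=\{z_i=0\}$ for $i=0,1,2$, and let $H=H_0\cup H_1\cup H_2$. Choose hyperplanes $H'_1,\dots,H'_{2n+1}$ in general position, different from $H_0,H_1,H_2$. Given $0<r<1/2$, consider the following patches.
\begin{description}
\item[P1)] The patches $(H_i,H_i)$, $i=0,1,2$.
\item[P2)] The patches $(H'_a\cap H,H'_a)$, $1\le a\le2n+1$.
\item[P3)] For distinct $i,j\in\{0,1,2\}$, $l\in\{0,\dots,n\}\setminus\{i,j\}$ and $t\in\{r,2r\}$, the patch with
$$D=\{z_i=t\,z_l\},\qquad A=\{z\in D:\ |z_j|\le|z_i|\}.$$
\end{description}
The patches {\bf P1)} have total measure $3\,{\sf v}_n$, and the patches {\bf P2)} have measure zero. On a set $A$ in {\bf P3)} one has $|z_j|\le|z_i|\le2r|z|$. Hence $A$ is close to $H_i$ when $r$ is small. Moreover, $z_j$ restricts to a linear form of norm one on the hyperplane $z_i=tz_l$, so the measure of $A$ tends to $0$ with $r$. The number of patches does not depend on $r$.

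In view of Proposition~\ref{p.shatter}, the upper bound of Theorem~\ref{t.three} is a consequence of the next statement.

\begin{prop}\label{p.cross}
Every Brody curve of $\PP^n$ crosses one of the patches {\bf P1)}--{\bf P3)}.
\end{prop}

We need the following lemma.

\begin{lemm}\label{l.exp}
Let $g_i=e^{P_i}$, $i=0,1,2$, where the $P_i$ are polynomials whose differences are not all constant, and let $r>0$. There are an ordering $(i,j,l)$ of $\{0,1,2\}$ and a point $\zeta$ such that $g_i/g_l$ is not constant and
$$g_i(\zeta)=r\,g_l(\zeta),\qquad|g_j(\zeta)|\le|g_i(\zeta)| .$$
\end{lemm}

\begin{demo}
Write $\phi_i=\Re P_i$. A non-constant harmonic polynomial tends to $+\infty$ or to $-\infty$ along all but finitely many rays from the origin, and both signs occur.

There are an index $l$ and a ray along which $\phi_l-\phi_i\to+\infty$ for both $i\ne l$. Indeed, if two of the functions $\phi_i$ differ by a constant, let $l$ be the third index and choose the ray accordingly. Otherwise take a ray along which the three differences tend to $\pm\infty$, and let $\phi_l$ be the function that is eventually the largest. In particular, $P_i-P_l$ is not constant for $i\ne l$.

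The function $\psi=\phi_l-\max_{i\ne l}\phi_i$ tends to $+\infty$ along this ray and to $-\infty$ along another one. So it takes the value $\log(1/r)$ on every large circle. Therefore, for one of the two orderings $(i,j)$ of the remaining indices, the set
$$\{\phi_i-\phi_l=\log r,\ \ \phi_j\le\phi_i\}$$
is unbounded. Being semi-algebraic, it contains a path going to infinity. Along this path the polynomial $P_i-P_l$ tends to infinity and has real part $\log r$. Hence its imaginary part passes through a multiple of $2\pi$. At such a point $g_i=r\,g_l$.
\end{demo}

\begin{demo}[Proof of Proposition~\ref{p.cross}]
Let $f$ be a Brody curve. If $f$ is contained in $H$, then by Remark~\ref{r.green} it crosses a patch {\bf P2)}. If $f$ meets $H$ without being contained in it, then it crosses a patch {\bf P1)}. So assume that $f$ omits $H$, and write
$$f=[f_0:\dots:f_n],\qquad f_0=1,\quad f_1=e^{P_1},\quad f_2=e^{P_2},$$
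where all the functions are entire.

The functions $P_1$ and $P_2$ are polynomials. To see this, consider $v=\frac12\log\sum|f_l|^2\ge0$. Its Laplacian is a constant multiple of $|f'|^2$, hence it is bounded. So the mean of $v$ on $|\zeta|=R$ is $O(R^2)$. As $\Re P_i\le v$, the same bound holds for the mean of $(\Re P_i)^+$, and thus for that of $|\Re P_i|$. The Fourier coefficients of $\Re P_i$ on these circles then show that $P_i$ has degree at most two. There are two cases.

\medskip\noindent{\bf Case 1:} \emph{$P_1$ and $P_2$ are not both constant.} Lemma~\ref{l.exp}, with $P_0=0$, says that $f$ crosses a patch {\bf P3)} with $t=r$.

\medskip\noindent{\bf Case 2:} \emph{$f_0,f_1,f_2$ are constant.} Choose distinct $i,j\in\{0,1,2\}$ with $|f_j|\le|f_i|$. As $f$ is not constant, some $f_l$ with $l\ge3$ is not constant. By Picard's theorem it takes one of the values $f_i/r$ and $f_i/(2r)$. At such a point $f$ crosses a patch {\bf P3)}.
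\end{demo}

\subsection{The lower bound}\label{ss.lower}

Let $d\ell$ be the unitarily invariant probability on the space of projective lines. If a line meets $K$ in at most two points, the complement of $K$ contains an entire curve. So the lower bound of Theorem~\ref{t.three} follows from the next inequality.

\begin{prop}\label{p.crofton}
For every Borel set $K\subset\PP^n$ with $\cH^k(K)<\infty$,
$$\int\#(K\cap\ell)\,d\ell\le\frac{\cH^k(K)}{{\sf v}_n}.$$
\end{prop}

We use the following form of the Besicovitch--Federer theorem.

\begin{theor}[\cite{HJJL}]\label{t.bf}
Let $\pi_\lambda\colon\RR^m\to\RR^k$ be linear maps depending affinely on a parameter $\lambda$ in a bounded open subset of a Euclidean space. Assume that they are \emph{transversal}: there is $c>0$ such that, for every unit vector $w$, the derivative $T$ of $\lambda\mapsto\pi_\lambda w$ satisfies $\det(TT^{t})\ge c^2$ wherever $|\pi_\lambda w|\le c$. If $E$ is a bounded, purely $k$-unrectifiable Borel set with $\cH^k(E)<\infty$, then $\pi_\lambda(E)$ has measure zero for almost every $\lambda$.
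\end{theor}

\begin{demo}[Proof of Proposition~\ref{p.crofton}]
The set $K$ is the disjoint union of a purely $k$-unrectifiable Borel set $E$ and of countably many Borel subsets of $k$-dimensional $C^1$ submanifolds.

Almost every line misses $E$. To see this we may assume that $E$ is a bounded subset of an affine chart $\CC^{n-1}\times\CC$. Almost all lines are fibers of the maps $\pi_\lambda(z',z_n)=z'-\lambda z_n$, with $\lambda\in\CC^{n-1}$. The measure $d\ell$ has a smooth density with respect to $\lambda$ and the value of $\pi_\lambda$. The derivative of $\pi_\lambda w$ with respect to $\lambda$ is $-w_n\,{\rm Id}$. If $\lambda$ is bounded, $|w|=1$ and $\pi_\lambda w$ is small, then $|w_n|$ is bounded below. So Theorem~\ref{t.bf} applies.

Now let $A$ be a Borel subset of a $k$-dimensional $C^1$ submanifold. The Poincar\'e formula in homogeneous spaces \cite{Ho} gives a constant $c_n$ such that
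$$\int\#(A\cap\ell)\,d\ell=c_n\int_A\sigma(x)\,d\cH^k(x).$$
Here $\sigma(x)$ is the mean, over the unit vectors $v\in T_x\PP^n$, of the area of the orthogonal projection of the square spanned by $v$ and $iv$ on the real normal plane of $A$ at $x$. Let $e_1,e_2$ be a real orthonormal basis of this plane, and let $\langle\cdot,\cdot\rangle$ be the Hermitian product. The area in question is
$$\big|\Im\big(\langle v,e_1\rangle\overline{\langle v,e_2\rangle}\big)\big|\le\tfrac12\big(|\langle v,e_1\rangle|^2+|\langle v,e_2\rangle|^2\big),$$
with equality when $e_2=ie_1$. Hence $\sigma\le1/n$, with equality on complex hypersurfaces. Taking for $A$ a hyperplane gives $c_n/n=1/{\sf v}_n$. The proposition follows by summation.
\end{demo}

The proof of Theorem~\ref{t.three} is now complete.

\section{Bounded plurisubharmonic functions off a Cantor set}\label{s.affine}

To prove Theorem~\ref{t.affine} we start from a function that fails to be plurisubharmonic only in a spherical shell. We then improve it infinitely many times, by two operations. The first one disconnects the set where it fails, and the second one makes this set thin.

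\subsection{Two modifications}

Let $G=\{|z|<2\}\subset\CC^n$ and $I=(-2,1)$.

\begin{defi}[Defect]
The \emph{defect} $E(u)$ of a smooth function $u\colon G\to\RR$ is the set of points where $u\notin I$ or $\cL u$ is not positive definite. Given an open set $V\Subset G$, a \emph{modification of $u$ in $V$} is a smooth function equal to $u$ outside a compact subset of $V$.
\end{defi}

In the next two lemmas we assume that $E(u)$ is a compact subset of $V$. The same is then true for every modification of $u$ in $V$.

Both proofs begin in the same way. Choose a smooth function $\chi_0\colon G\to[0,1]$ equal to $1$ on $E(u)$ and with compact support $F\subset V$. The function $v=(1-\chi_0)u$ takes values in $I$, and $\cL v>0$ off $F$. Fix $A>0$ with
\begin{equation}\label{e.A}
\cL v(\xi)+A|\xi|^2>0\qquad\mbox{on $F$, for $\xi\ne0$},
\end{equation}
and a smooth function $\chi\colon G\to[0,1]$, compactly supported in $V$ and equal to $1$ near $F$.

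\begin{lemm}[Cutting]\label{l.cut}
For every sphere $S\subset\CC^n$ there is a modification $u'$ of $u$ in $V$ with $E(u')\cap S=\emptyset$.
\end{lemm}

\begin{demo}
Write $S=\{\rho=0\}$ with $\rho=|z-a|^2-R^2$. Let $\chi'\ge0$ be smooth, compactly supported in $V$ and equal to $1$ on $\supp\chi$. Put
$$u'=v+A\chi\rho+B\chi'\rho^2 .$$
On $S\cap G$ we have $u'=v\in I$ and
$$\cL u'(\xi)=\cL v(\xi)+A\chi|\xi|^2+2A\Re\big(\partial\chi(\xi)\overline{\partial\rho(\xi)}\big)+2B\chi'|\partial\rho(\xi)|^2 .$$
Off $\supp\chi$ this form is positive definite for every $B\ge0$. On the compact set $S\cap\supp\chi$ it is positive on the non-zero vectors with $\partial\rho(\xi)=0$, by \eqref{e.A} and because $\cL v>0$ off $F$. Hence it is positive definite there when $B$ is large.
\end{demo}

\begin{lemm}[Thinning]\label{l.thin}
There is $C>0$ such that, for every small $r$, some modification $u'$ of $u$ in $V$ has its defect covered by at most $C/h_0(r)$ open balls of diameter $r$.
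\end{lemm}

\begin{demo}
Choose $\theta>0$ so small that $v+2\theta\in I$ on $\supp\chi$ and $\cL(v+2\theta\chi)>0$ off $F$. This is possible because $d\chi$ has compact support disjoint from $F$.

We first construct a small function with a large Levi form outside a thin set. Let $g$ be a Green function of the square torus, that is, a $\ZZ[i]$-periodic function on $\CC$ with $\Delta g=1-\sum_{p\in\ZZ[i]}\delta_p$. It is smooth except for logarithmic poles at the lattice points. For $t<1/4$, let $g_t$ be its convolution with a standard mollifier supported in $|w|<t$. Then $|g_t|\le C_0\log(1/t)$, and $\Delta g_t=1$ outside the $t$-neighborhood of the lattice. Put
$$s^2=\frac{\theta}{16\,nAC_0\log(1/r)},\qquad\psi(z)=4As^2\sum_{j=1}^ng_{r/s}(z_j/s).$$
For small $r$ we have $4r<s<1$, and so $|\psi|\le\theta/4$. Moreover, $\cL\psi(\xi)=A|\xi|^2$ outside the set
$$T=\{z:\ {\rm dist}(z_j,s\,\ZZ[i])\le r\mbox{ for some }j\}.$$
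The set $T\cap G$ is contained in $O(s^{-2})=O(\log(1/r))$ tubes of radius $r$ around hyperpl-anes. The part of each tube in $G$ is covered by $O(r^{2-2n})$ open balls of diameter $r$. So it suffices to find $u'$ with $E(u')\subset T$.

Let $v_1=v+\psi+\theta(2\chi-1)$. By \eqref{e.A} and the choice of $\theta$, one has $\cL v_1>0$ on $G\setminus T$. Let $\mu$ be a smooth convex function with $\mu(t)=0$ for $t\le-\theta/2$ and $\mu(t)=t$ for $t\ge\theta/2$, so that $0\le\mu'\le1$. Define the regularized maximum
$$u'=v+\mu(v_1-v).$$
Where $\chi=0$ we have $v_1-v\le-3\theta/4$ and $u'=v=u$. So $u'$ is a modification of $u$ in $V$. It takes values in $I$, as $v\le u'\le v+2\theta$ on $\supp\chi$. Near $F$ we have $v_1-v\ge3\theta/4$ and $u'=v_1$, so $\cL u'>0$ on $F\setminus T$. Finally, off $F\cup T$,
$$\cL u'\ge(1-\mu')\,\cL v+\mu'\,\cL v_1>0 .$$
Hence $E(u')\subset T$.
\end{demo}

\subsection{Proof of Theorem~\ref{t.affine}}

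\begin{demo}[Existence]
Let $V_0=\{1<|z|<1+\delta\}$. Take a smooth function $u_0$ on $G$ equal to $1-\delta+\frac\delta8|z|^2$ near $\{|z|\le1\}$ and to $\frac\delta8|z|^2-1$ near $\{1+\delta\le|z|<2\}$. Its defect is a compact subset of $V_0$. Enumerate as $S_1,S_2,\dots$ the spheres with rational center and radius.

Apply Lemmas~\ref{l.cut} and \ref{l.thin} alternately, each time replacing the open set by a small neighborhood of the new defect. We obtain open sets $V_0\Supset V_1\Supset\cdots$ and functions $u_j$ such that:
\begin{itemize}
\item $u_{j+1}$ is a modification of $u_j$ in $V_j$, and $E(u_{j+1})$ is a compact subset of $V_{j+1}$;
\item $\overline V_{2j-1}\cap S_j=\emptyset$;
\item $\overline V_{2j}$ is covered by $N_j$ balls of diameter $r_j<1/j$, with $N_j\,h(r_j)<1/j$.
\end{itemize}
The last condition can be met because $\liminf h/h_0=0$.

The compact set $K'=\bigcap\overline V_j$ misses all the spheres $S_j$, so it is totally disconnected. It satisfies $\cH^h(K')=0$. On $G\setminus\overline V_j$ all the functions $u_i$ with $i\ge j$ coincide, and they have no defect there. So they define a smooth strictly plurisubharmonic function $u_\infty\colon G\setminus K'\to I$, equal to $u_0$ off $V_0$.

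Let $\vartheta$ be a smooth convex function vanishing on $(-\infty,-1/2]$ and equal to the identity on $[1/2,\infty)$. The function $u=\vartheta\circ u_\infty$, extended by zero outside $G$, has the required properties on $\CC^n\setminus K'$. The set $K'$ is not empty, since bounded plurisubharmonic functions on $\CC^n$ are constant.

It remains to eliminate the isolated points $p_1,p_2,\dots$ of $K'$, if there are any. For each $i$, add to $K'$ a Cantor set in $V_0$ that contains $p_i$, has diameter less than $1/i$ and has zero $\cH^h$-measure. The union is a Cantor set $K$ with $\cH^h(K)=0$, and we restrict $u$ to its complement.
\end{demo}

\begin{demo}[Sharpness]
Let $u$ be bounded and plurisubharmonic on $\CC^n\setminus K$, and let $K\subset\{|z|\le R\}$. The function $u$ is constant on every line missing this ball. At a point with $|z|>R$, the directions of such lines form a non-empty open set, and so contain a basis. Moving successively in these directions shows that $u$ is locally constant on $\{|z|>R\}$. Let $c$ be its value there.

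For $z'\in\CC^{n-1}$ let $K_{z'}=\{z_n:(z',z_n)\in K\}$. For each $j\geq 2$, cover $K$ by closed sets $U_{j,i}$ of diameters $d_{j,i}<1/j$ with $\sum_ih_0(d_{j,i})\le\cH^{h_0}(K)+1$. Let $\Sigma_j(z')$ be the sum of the numbers $1/\log(1/d_{j,i})$ over the indices $i$ such that $U_{j,i}$ meets the line over $z'$. The projection of $U_{j,i}$ has measure $O(d_{j,i}^{2n-2})$, so the integrals of the functions $\Sigma_j$ are bounded. By Fatou's lemma, $\liminf\Sigma_j(z')<\infty$ for almost every $z'$.

For these $z'$ the compact set $K_{z'}$ has finite Hausdorff measure for the gauge $1/\log(1/r)$. By the theorem of Erd\H{o}s and Gillis \cite{EG}, it has zero logarithmic capacity. Therefore $u(z',\cdot)$ extends to a bounded subharmonic function on $\CC$, and it is identically $c$. Thus $u=c$ almost everywhere. Being plurisubharmonic, $u$ equals $c$ everywhere.
\end{demo}

\subsection{The Kobayashi metric of the complement}

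\begin{demo}[Proof of Corollary~\ref{c.oka}]
Take $K$ and $u$ given by Theorem~\ref{t.affine} for $\delta=1/4$ and a gauge equal to $r^{2n-2}/\log^2(1/r)$ near $0$. Then $K$ has Hausdorff dimension at most $2n-2$. By the second part of the theorem $\cH^{h_0}(K)=\infty$, so the dimension is exactly $2n-2$.

We now follow Sibony \cite{Si}. Let $|p|<1$ and $\rho=1-|p|$. Choose a smooth function $\beta\colon(0,\infty)\to(0,1]$ with $\beta(t)=t$ for $t\le1/4$ and $\beta(t)=1$ for $t\ge1/2$. The function $\log\beta(|z-p|^2/\rho^2)$ is plurisubharmonic near $p$, smooth elsewhere, and supported in a compact subset of the unit ball. On this ball $\cL u=\frac\delta8|\xi|^2$. Hence for large $B$ the function
$$\Psi(z)=\log\beta(|z-p|^2/\rho^2)+B\,u(z)$$
is plurisubharmonic on $\CC^n\setminus K$, and $\Psi\le B$.

Let $f\colon\DD\to\CC^n\setminus K$ be holomorphic with $f(0)=p$. The function $\Psi(f(\zeta))-2\log|\zeta|$ is subharmonic on the punctured disc and bounded above near $0$. By the maximum principle it is at most $B$. Letting $\zeta\to0$ gives
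$$2\log\big(|f'(0)|/\rho\big)+B\,u(p)\le B .$$
So $|f'(0)|\le\rho\,e^{B/2}$, and the Kobayashi--Royden pseudometric is non-degenerate at $p$. In particular, $\CC^n\setminus K$ is not an Oka manifold.
\end{demo}

\end{document}
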